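\documentclass[10pt,reqno]{amsart}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[text={150mm,240mm},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Lk}[1]{\mathsf{L}_k(#1)}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cC}{\mathscr{C}}
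\newcommand{\cA}{\mathscr{A}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fus}{\boxtimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Rigidity of weight modules for higher-rank logarithmic vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weight modules are studied for quasi-lisse vertex operator algebras whose associated variety has trivial Hamiltonian reduction by a torus of inner automorphisms. The finitely generated weight modules are shown to form a braided tensor category in the sense of Huang, Lepowsky and Zhang. This category is ribbon when the algebra is simple and self-dual. The conjectured rigid tensor structure, previously established for $\fsl_2$, is thereby obtained for $\fsl_3$ and $\fsp_{2n}$ at all admissible levels with denominator $2$, and for the subregular W-algebras of types $A$ and $B$ at all non-degenerate admissible levels. Every admissible affine vertex operator algebra whose finitely generated weight modules have finite multiplicities is covered. The proof passes through an infinite-order extension of the parafermion coset and a Heisenberg algebra. It requires no classification of modules.
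\end{abstract}

\maketitle

\section{Introduction}

Affine vertex operator algebras at non-integral admissible levels, and their W-algebras, supply the main examples of logarithmic conformal field theories with continuous spectrum. Such a theory is built from weight modules, among them the relaxed highest-weight modules and their spectral flows. Most of these have infinite-dimensional $L_0$-eigenspaces and no lowest conformal weight, so the usual sufficient conditions for the tensor theory of Huang, Lepowsky and Zhang \cite{HLZ} fail. Weight modules are nevertheless conjectured to form a rigid braided tensor category. This conjecture underlies the Verlinde-type calculations of \cite{CR} and their successors.

For $\Lk{\fsl_2}$, the conjecture is now a theorem. The tensor structure was constructed by Creutzig \cite{Cr} and rigidity was proved in \cite{CMY3,NORW}; see \cite{CL} for the relation with quantum $\fsl_{2|1}$. Bosonic ghosts \cite{AW} and certain extensions of singlet algebras \cite{CMY2} have also been treated, which accounts for some special levels in higher rank. These proofs use detailed knowledge of the modules. Fusion rules have been predicted for $\Lk{\fsl_3}$ with denominator $2$ \cite{KRW,FRR} and for the Bershadsky--Polyakov algebras \cite{FR}. To our knowledge, the existence of the tensor product has remained open for these families, as has its exactness.

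We settle both questions for a class of algebras defined by a condition on Zhu's Poisson algebra $R_\V=\V/C_2(\V)$. Let $\V=\bigoplus_{n\ge0}\V_n$ be a strongly finitely generated vertex operator algebra of CFT type. Fix a subspace $\fh\subseteq\V_1$ whose zero modes annihilate $\fh$ and act semisimply on $\V$. We refer to $\fh$-weights as \emph{charges} and indicate them by superscripts. The charges of $\V$ are required to generate a lattice $Q$ with $\CC\otimes_\ZZ Q=\fh^*$. We call $\V$ \emph{toric} if
\begin{itemize}
\item[(T1)] the class of the conformal vector $\omega$ is nilpotent in $R_\V$, and
\item[(T2)] the algebra $R_\V^0/\fh R_\V^0$ is finite-dimensional.
\end{itemize}
Condition (T1) holds if $\V$ is quasi-lisse \cite[Sec.~3]{AK}. Condition (T2) says that the Hamiltonian reduction of the associated variety $X_\V$ by the torus $T=\Hom(Q,\CC^\times)$ is a point.

A \emph{weight module} is a weak $\V$-module on which the zero modes of $\fh$ act semisimply and in which each vector lies in a finite-dimensional subspace preserved by $L_0$ and the $h_{(n)}$, with $h\in\fh$ and $n\ge0$. Let $\cW$ be the category of finitely generated weight modules.

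\begin{theorem}\label{thm:main}
Let $\V$ be a toric vertex operator algebra.
\begin{enumerate}
\item Each $M\in\cW$ has finite length. On each charge space $M^\lambda$, the generalised eigenspaces of $L_0$ are finite-dimensional and the real parts of the eigenvalues are bounded below.
\item $\cW$ carries the braided tensor structure of \cite{HLZ}.
\item Suppose that $\V$ is simple and that some $\rho\in\fh$, taking integer values on $Q$, satisfies
\begin{equation}\label{eq:selfdual}
L_1v=\rho_{(1)}v\quad\text{for all }v\in\V_1.
\end{equation}
Then, $\cW$ is rigid. If $\V$ is self-dual, so that we may take $\rho=0$, then $\cW$ is ribbon.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The category $\cW$ is a rigid braided tensor category for each of the following:
\begin{itemize}
\item $\Lk{\fsl_3}$, with $k=-3+\frac u2$ and $u\ge3$ odd;
\item $\Lk{\fsp_{2n}}$, with $n\ge2$ and $k\in-\frac12+\ZZ_{\ge0}$;
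\item the simple subregular W-algebras of $\fsl_n$, $n\ge3$, and $\mathfrak{so}_{2n+1}$, $n\ge2$, at non-degenerate admissible levels.
\end{itemize}
\end{corollary}

The method comes from the work of Auger, Creutzig and Ridout \cite{ACR} on $\Lk{\fsl_2}$. They decompose the algebra as $\bigoplus_\lambda\Fock_\lambda\otimes\mathcal{C}_\lambda$ over its Heisenberg subalgebra and parafermion coset, following \cite{CKLR}. They then assemble infinitely many of the simple currents $\mathcal{C}_\lambda$ into a new algebra. For $k<0$, its conformal weights grow quadratically in $\lambda$ and its representation theory has much better finiteness properties. Fusion is transported between the algebras by induction, the existence of the tensor structure being assumed.

We use the same regluing to \emph{construct} the tensor structure. To force quadratic growth, whatever the sign of the level, we also glue in the Fock modules of a positive-definite lattice $\Gamma$ with a surjection $\pi\colon\Gamma\to Q$:
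\begin{equation}
\begin{array}{ccc}
\V & \xrightarrow{\quad\text{extension}\quad} & \A=\V\otimes\V_\Gamma\\[4pt]
{\scriptstyle\text{neutral part}}\Big\downarrow & & \Big\downarrow{\scriptstyle\text{neutral part}}\\[4pt]
\V^0 & \xrightarrow{\quad\text{extension}\quad} & \UU=\bigoplus_{x\in\Gamma}\V^{\pi(x)}\otimes\Fock_x.
\end{array}
\end{equation}
In the examples, $\V^0$ is the tensor product of the Heisenberg algebra and the parafermion coset. We shall see that $\UU$ is $C_2$-cofinite modulo its Heisenberg fields. It is a bosonic relative of the Kazama--Suzuki coset \cite{KS,FST}, which is also the route taken for $\fsl_2$ in \cite{Cr}. For rigidity, we adapt to non-semisimple categories a counting argument that Etingof and Penneys \cite{EP} introduced for semisimple ones.

\subsection{Tensor categories and filtrations}

We collect here the general results that will be used. A category of modules is said to have an \emph{HLZ structure} if it has the vertex and braided tensor structure of \cite{HLZ}. The fusion product $M\fus N$ then represents logarithmic intertwining operators and is spanned by the coefficients of the universal one. The associativity and braiding isomorphisms are determined by convergent products and iterates of intertwining operators.

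Let $\UU$ be any vertex operator algebra of CFT type. For a $\UU$-module $N$, let $C_1(N)$ be the span of the $u_{(-1)}w$ with $\wt u>0$. For $n\ge2$, let $C_n(N)$ be the span of all the $u_{(-n)}w$. The action of $L_0$ on a grading-restricted module is not required to be semisimple.

\begin{result}[\cite{CJORY,CY}, see also {\cite[Sec.~7]{CMY1}}]\label{res:hlz}
Suppose that every finitely generated grading-restricted $\UU$-module is $C_1$-cofinite and has finite length. Then, the category $\cC$ of these modules has an HLZ structure.
\end{result}

\begin{result}[\cite{CMY1,CKM}]\label{res:ind}
In this situation, the HLZ structure extends to the category $\Ind\cC$ of unions of modules in $\cC$. If $\A$ is a vertex operator algebra that contains $\UU$ conformally and belongs to $\Ind\cC$, then the category of $\A$-modules belonging to $\Ind\cC$ has an HLZ structure.
\end{result}

\begin{result}[\cite{Li05}]\label{res:li}
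If the class of $u$ is nilpotent in $R_\UU$ and $n\ge2$, then $u_{(-1)}^m\one\in C_n(\UU)$ for large $m$.
\end{result}
\noindent Indeed, the associated graded of Li's decreasing filtration is an $R_\UU$-module, so a fixed power of $u_{(-1)}$ raises the filtration degree. All sufficiently deep terms of this filtration lie in $C_n(\UU)$, by \cite[Thm.~3.5]{Li05}.

\begin{result}[\cite{Zhu,ALY}]\label{res:zhu}
The images of the spaces $\bigoplus_{m\le n}\UU_m$ form an algebra filtration of Zhu's algebra $\Zhu(\UU)$. The identity of $\UU$ induces a surjection $R_\UU\to\gr\Zhu(\UU)$ of graded algebras.
\end{result}

\subsection{Outline and results}

Section~\ref{sec:V} checks that the algebras of Corollary~\ref{cor:main} satisfy the hypotheses of Theorem~\ref{thm:main}. It also shows that part (1) of the theorem fails for every admissible affine vertex operator algebra that is not toric (Proposition~\ref{prop:sharp}).

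The algebra $\UU$ is studied in Section~\ref{sec:U}. We show that $R_\UU$ is finite over its Heisenberg fields (Proposition~\ref{prop:finite}) and that the conformal vector is, up to a nilpotent element, a quadratic form in these fields (Proposition~\ref{prop:quadratic}). The first fact gives $C_1$-cofiniteness and the second gives finite length.

Parts (1) and (2) of Theorem~\ref{thm:main} are deduced in Section~\ref{sec:fusion}, together with an exponential bound on iterated fusion products. Section~\ref{sec:rigid} shows that this bound implies rigidity. We do not compute fusion rules here, nor do we prove the Verlinde formulae that are conjectured to give them.

\section{The toric vertex operator algebra $\V$}\label{sec:V}

\subsection{Weight modules}

Define $\kappa$ by $h_{(1)}h'=\kappa(h,h')\one$, for $h,h'\in\fh$, and let $\fh_\RR$ be the real form of $\fh$ on which $Q$ is real-valued. We make no assumption on the signature or rank of $\kappa$.

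In any weak module, the vectors that lie in a finite-dimensional subspace preserved by $L_0$ and the $h_{(n)}$, $n\ge0$, form a submodule, by the commutator formula. Relaxed highest-weight modules are therefore weight modules. So is any module that is graded by charge and has the finiteness properties for $L_0$ stated in Theorem~\ref{thm:main}(1). The theorem thus identifies $\cW$ with the category that is usually defined by imposing these properties.

If $\rho\in\fh$ takes integer values on $Q$, then the \emph{spectral flow} $\sigma^\rho(M)$ is obtained from $M$ by replacing $Y(v,z)$ with $Y(\Delta(\rho,z)v,z)$, where
\[
\Delta(\rho,z)=z^{\rho_{(0)}}\exp\Bigl(-\sum_{n\ge1}\frac{\rho_{(n)}}{n}(-z)^{-n}\Bigr)
\]
is Li's operator \cite{Li97}. This shifts $h_{(0)}$ by a constant, $L_0$ by $\rho_{(0)}$ plus a constant, and $L_{-1}$ by $\rho_{(-1)}$. In particular, $\sigma^\rho$ is an autoequivalence of $\cW$.

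\subsection{Examples}\label{sec:examples}

As $R_\V^0$ is finitely generated, (T2) holds if the $T$-invariant functions of positive degree vanish at every point of $X_\V$ at which $\fh$ vanishes.

For $k$ admissible, $X_{\Lk{\fg}}$ is the closure of a nilpotent orbit $\mathbb{O}$ that depends only on the denominator $v$ of $k$ \cite{Ar1}. The level is \emph{non-degenerate} if $\mathbb{O}$ is the regular orbit. In types $A$ and $C$, the tables of \cite{Ar1} show that $\mathbb{O}$ is the minimal orbit precisely for
\begin{equation}\label{eq:list}
\fsl_2\text{ with }v\ge2,\qquad\fsl_3\text{ with }v=2,\qquad\fsp_{2n}\text{ with }v=2\quad(n\ge2).
\end{equation}

\begin{proposition}\label{prop:examples}
The algebras $\Lk{\fg}$ in \eqref{eq:list} and the W-algebras of Corollary~\ref{cor:main} are toric and satisfy \eqref{eq:selfdual}.
\end{proposition}
\begin{proof}
They are all quasi-lisse, so (T1) holds. In the affine cases, we take $\fh$ to be the Cartan subalgebra and $\rho=0$. An element of the minimal orbit of $\fsl_n$ is a rank one matrix $(p_iq_j)$. An element of that of $\fsp_{2n}\cong\Sym^2\CC^{2n}$ is the square of a vector $(p,q)$. In both cases, $\fh$ vanishes at this element only if $p_iq_i=0$ for all $i$. A one-parameter subgroup of $T$ then contracts it to $0$, so (T2) holds.

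For the W-algebras, $\fh$ is spanned by the Heisenberg generator $J$. These algebras are the quantum Hamiltonian reductions of $\Lk{\fg}$ \cite{AvE}, so $X_\V$ is the subregular slice in the nilpotent cone \cite{Ar1}. This is a Kleinian surface of type $A$ on which $T$ acts non-trivially \cite{Sl}. The reduced quotient of $R_\V^0$ is therefore a graded domain of dimension at most $1$. The function $J$ is non-zero in this domain because its Hamiltonian vector field generates the action. This gives (T2).

With the Dynkin conformal vector, $J$ is primary and spans the space of conformal weight $1$, so \eqref{eq:selfdual} holds with $\rho=0$. The grading is integral except for $\fsl_n$ with $n$ odd, where the generators of charge $\pm1$ have conformal weight $\frac n2$. In this case, we subtract $\frac12\partial J$ from the conformal vector. These generators then have conformal weights $\frac12(n\pm1)\ge1$, the class of $\omega$ in $R_\V$ is unchanged, and $L_1$ is shifted by $J_{(1)}$. Thus, \eqref{eq:selfdual} holds with $\rho=J$, both sides being zero on charged vectors.
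\end{proof}

Corollary~\ref{cor:main} therefore follows from Theorem~\ref{thm:main}. The affine part of our list cannot be enlarged.

\begin{proposition}\label{prop:sharp}
Let $k$ be a non-integral admissible level that does not appear in \eqref{eq:list}. Then, $\Lk{\fg}$ has a finitely generated weight module in which a simultaneous generalised eigenspace of $\fh$ and $L_0$ is infinite-dimensional.
\end{proposition}
\begin{proof}
Let $r$ be the rank of $\fg$. The minimal orbit has dimension $2h^\vee-2$, which equals $2r$ in types $A$ and $C$ and is larger otherwise. Hence, $\dim\mathbb{O}>2r$. No root coordinate vanishes at a generic point of $\mathbb{O}$, so the generic $T$-orbit is closed and has dimension $r$. It follows that the moment map $\mathbb{O}\to\fh^*$ is dominant and that $\CC[\overline{\mathbb{O}}]^T$ has dimension greater than $r$.

Let $Z=\Zhu(\Lk{\fg})$. The reduced spectrum of $\gr Z$ is $\overline{\mathbb{O}}$ \cite[Thm.~9.3]{Ar2}, so some element of $Z^0$ has powers that are linearly independent over $\Sym\fh$. By generic freeness, $Z^0/\mathfrak{m}Z^0$ is infinite-dimensional for some maximal ideal $\mathfrak{m}$ of $\Sym\fh$. This is a charge space of the cyclic $Z$-module $Z/Z\mathfrak{m}$. Since $Z$ is a finite product of primitive quotients of the enveloping algebra of $\fg$ \cite{AvE}, the class of $\omega$ is algebraic in $Z$. The $\Lk{\fg}$-module induced from $Z/Z\mathfrak{m}$ is thus a weight module with the required property.
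\end{proof}

\begin{remark}
Tensor products of toric algebras are toric. The definition also allows $\fh=0$, in which case toric means $C_2$-cofinite and the tensor structure is due to Huang \cite{Hu}.
\end{remark}

\subsection{Symbols}

We shall need the standard increasing filtration \cite{Li04}. Let $\UU$ be any vertex operator algebra of CFT type and $N\ne0$ a weak module generated by a finite-dimensional subspace $N_0$. Let $G_pN$ be the span of the vectors
\[
u^1_{(n_1)}\cdots u^r_{(n_r)}w,\qquad w\in N_0,\quad n_i\in\ZZ,\quad\textstyle\sum_i\wt u^i\le p.
\]
For $u\in\UU_d$, the mode $u_{(n)}$ induces an operator $\bar u_{(n)}$ of degree $d$ on $\gr N$. Let $O_N$ be the graded algebra generated by these operators, so that $\gr N=O_NN_0$.

\begin{lemma}\label{lem:symbol}
The algebra $O_N$ is commutative and $u\mapsto\bar u(z)=\sum_n\bar u_{(n)}z^{-n-1}$ defines an algebra homomorphism $R_\UU\to O_N(\!(z)\!)$.
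\end{lemma}
\begin{proof}
The commutator $[u_{(m)},v_{(n)}]$ is a sum of modes of vectors of conformal weight less than $\wt u+\wt v$, so $O_N$ is commutative. An element of $O_N$ that annihilates $N_0$ is therefore zero, whence $\bar u_{(n)}=0$ for large $n$. The modes of $u_{(-1)}v$ and $u_{(-2)}v$ are sums of products of a mode of $u$ and a mode of $v$. The former vector has conformal weight $\wt u+\wt v$ and is sent to $\bar u(z)\bar v(z)$. The latter has greater conformal weight and so is sent to $0$.
\end{proof}

Applying this to $\V$ itself, with $N_0=\CC\one$, gives a filtration of vertex algebras whose associated graded $S=\gr\V$ is commutative. Thus, $S$ is a differential algebra in which $Y(s,z)$ is multiplication by $e^{z\partial}s$. Choose finitely many generators of $R_\V$ with definite positive conformal weights and definite charges $\lambda_i$. Their images $s_i$ generate $S$ as a differential algebra. The homomorphism of the lemma becomes
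\begin{equation}\label{eq:arc}
R_\V\longrightarrow S[\![z]\!],
\end{equation}
sending the $i$-th generator to $e^{z\partial}s_i$.

\section{The extended coset $\UU$}\label{sec:U}

From here on, $\V$ is toric. The letter $C$ denotes positive constants that may change from line to line.

\subsection{$\UU$ as a subalgebra and an extension}

By (T1) and Result~\ref{res:li}, there is a relation
\begin{equation}\label{eq:C4}
\omega_{(-1)}^m\one=\sum_ia^i_{(-4)}b^i
\end{equation}
in $\V$, where the sum is finite and $a^i$ and $b^i$ have opposite charges. Let $\Lambda\subset Q$ be a finite generating set that contains the charges of the $a^i$. Define
\[
\Gamma=\bigoplus_{\lambda\in\Lambda}\ZZ\varepsilon_\lambda,\qquad(\varepsilon_\lambda,\varepsilon_\mu)=2\delta_{\lambda\mu},\qquad\pi(\varepsilon_\lambda)=\lambda.
\]
We write $\V_\Gamma=\bigoplus_{x\in\Gamma}\Fock_x$ for the lattice vertex operator algebra, $e^x$ for the highest-weight vector of the Fock module $\Fock_x$, and $\fl=\CC\otimes_\ZZ\Gamma$ for the Heisenberg fields. For $h,h'\in\fh$, put
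\[
\hat h=\frac12\sum_{\lambda\in\Lambda}\lambda(h)\varepsilon_\lambda\in\fl,\qquad j_h=h-\hat h,\qquad B(h,h')=\kappa(h,h')+(\hat h,\hat h').
\]
Then, $(\hat h,x)=\pi(x)(h)$ and $h\mapsto\hat h$ identifies $\fh$ with the orthogonal complement of $\ker\pi$. As $(\hat h,\hat h)=\frac12\sum_{\lambda\in\Lambda}\lambda(h)^2$, we may enlarge $\Lambda$ so that
\begin{equation}\label{eq:positive}
\re B\text{ is positive-definite on }\fh_\RR.
\end{equation}
We fix such a $\Lambda$.

Let $\A=\V\otimes\V_\Gamma$. A weight module $M$ gives an $\A$-module $\tM=M\otimes\V_\Gamma$, whose eigenspaces for the zero modes of the $j_h$ are
\begin{equation}\label{eq:decomp}
\tM^\nu=\bigoplus_{x\in\Gamma}M^{\nu+\pi(x)}\otimes\Fock_x\qquad(\nu\in\fh^*).
\end{equation}
In particular, $\A=\bigoplus_{\nu\in Q}\A^\nu$ and we define $\UU=\A^0$. This is a conformal subalgebra of CFT type. It contains the Heisenberg fields $\fa=\fh\oplus\fl$ and each $\tM^\nu$ is a $\UU$-module.

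\subsection{The Poisson algebra of $\UU$}

\begin{proposition}\label{prop:finite}
$R_\UU$ is a finitely generated module over $\Sym\fa$.
\end{proposition}
\begin{proof}
Since $R_\UU$ is graded, it is enough to show that $C_2(\UU)+\fa_{(-1)}\UU$ has finite codimension in $\UU$. The filtration $G_p\V\otimes\V_\Gamma$ induces one on $\UU$, with associated graded vertex algebra
\[
\overline\UU=\bigoplus_{x\in\Gamma}S^{\pi(x)}\otimes\Fock_x.
\]
The codimension can only increase on passing to $\overline\UU$. We therefore show that the commutative algebra $\overline R=\overline\UU/(C_2(\overline\UU)+\fa_{(-1)}\overline\UU)$ is finitely generated by nilpotent elements.

The algebra $\overline R$ is spanned by the classes of the $P\otimes e^x$, where $P$ is a monomial of charge $\pi(x)$ in the $\partial^ks_i$. Modulo negative modes of $\fl$, we have
\[
Y(P_1\otimes e^y,z)(P_2\otimes e^{x-y})\equiv\pm z^{(y,x-y)}\bigl(e^{z\partial}P_1\bigr)P_2\otimes e^x.
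\]
Hence, the class of $(\partial^kP_1)P_2\otimes e^x$ is zero if $k+(y,x-y)>0$. It is a multiple of the product of the classes of $P_1\otimes e^y$ and $P_2\otimes e^{x-y}$ if $k+(y,x-y)=0$.

Choose $y_i\in\Gamma$ with $\pi(y_i)=\lambda_i$ and let $\Sigma$ consist of a basis of $\ker\pi$ and its negative. Consider an element $P\otimes e^x$ of positive conformal weight whose class is not in the square of the augmentation ideal of $\overline R$. Apart from the finitely many elements $s_i\otimes e^{y_i}$ and $1\otimes e^y$, $y\in\Sigma$, it must satisfy the following:
\begin{enumerate}
\item[(a)] $k+(y_i,x)<(y_i,y_i)$ for every factor $\partial^ks_i$ of $P$;
\item[(b)] $(y,x)<(y,y)$ for every $y\in\Sigma$;
\item[(c)] $P$ has no proper non-constant divisor of charge $0$.
\end{enumerate}

Let $m_i$ be the number of factors of $P$ of the form $\partial^ks_i$ and put $r=\sum_im_i$. The monoid of non-negative integer solutions of $\sum_in_i\lambda_i=0$ is finitely generated; let $b$ bound the entries of its generators. By (c), no non-zero solution is supported on $I=\{i:m_i>b\}$. The origin is thus not in the convex hull of the $\lambda_i$ with $i\in I$, so some $\theta_I\in\fh_\RR$ has $\lambda_i(\theta_I)\ge1$ for all $i\in I$. There are finitely many possibilities for $I$, so evaluating $\pi(x)=\sum_im_i\lambda_i$ on $\theta_I$ gives
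\[
r\le C(1+|x|).
\]
Write $x=\sum_im_iy_i+y'$, where $y'\in\ker\pi$ and $|y'|\le|x|+Cr$. By (a) and (b),
\[
|x|^2=\sum_im_i(y_i,x)+(y',x)\le Cr+C|y'|\le C(1+|x|).
\]
So $x$ is bounded. Then, $r$ is bounded and so are the derivative orders, by (a). This proves that $\overline R$ is finitely generated.

If $x\ne0$, then the class of $P\otimes e^x$ is nilpotent: the conformal weight of its $n$-th power is linear in $n$, whereas those of $S\otimes\Fock_{nx}$ are at least $\frac12n^2(x,x)$.

For $x=0$, note that $P\mapsto P\otimes\one$ defines an algebra homomorphism $S^0\to\overline R$ which annihilates the $\partial^kh$ with $h\in\fh$ and $k\ge0$. These elements have charge $0$. It therefore suffices to show that every non-constant monomial $P\in S^0$ lies in every prime ideal $\mathfrak{p}$ of $S$ that contains them. By \eqref{eq:arc}, we have a homomorphism $R_\V\to(S/\mathfrak{p})[\![z]\!]$ that annihilates $\fh$. Its target is a domain, so (T2) shows that it annihilates all elements of $R_\V^0$ of positive degree. With $m_i$ defined from $P$ as above, this gives $\prod_i(e^{z\partial}s_i)^{m_i}=0$ modulo $\mathfrak{p}$. For some $i$ with $m_i>0$, all the $\partial^ks_i$ must then lie in $\mathfrak{p}$. Hence, $P\in\mathfrak{p}$.
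\end{proof}

We write an element $\alpha\in\fa^*$ as a pair $(\nu,\xi)\in\fh^*\times\fl$, where $\alpha(j_h)=\nu(h)$ and $\alpha(y)=(\xi,y)$ for $y\in\fl$. Decompose $\xi=\hat\eta+\xi'$, with $\eta\in\fh$ and $\xi'\in\CC\otimes\ker\pi$, and define a quadratic form on $\fa^*$ by
\begin{equation}\label{eq:q}
q(\alpha)=\nu(\eta)+\tfrac12B(\eta,\eta)+\tfrac12(\xi',\xi').
\end{equation}
We regard $q$ as an element of $\Sym^2\fa$. Let $\omega_\UU=\omega+\omega_\Gamma$ be the conformal vector of $\UU$.

\begin{proposition}\label{prop:quadratic}
The class of $\omega_\UU+q$ is nilpotent in $R_\UU$.
\end{proposition}
\begin{proof}
As $R_\UU$ is finitely generated, we need only show that this class is annihilated by every algebra homomorphism $\varphi\colon R_\UU\to\CC$. Regard $\varphi$ as a functional on $\UU$ and let $(\nu,\xi)$ be its restriction to $\fa$. For $a\in\V^{\pi(y)}$ and $b\in\V^{-\pi(y)}$, the formula for lattice vertex operators gives
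\begin{equation}\label{eq:twopoint}
\varphi\bigl(Y(a\otimes e^y,z)(b\otimes e^{-y})\bigr)=\pm z^{-(y,y)}e^{z(\xi,y)}\varphi\bigl(Y(a,z)b\bigr).
\end{equation}
The left-hand side contains no positive powers of $z$ because $\varphi$ vanishes on $C_2(\UU)$. Taking $a=b=\one$ and $y\in\ker\pi$, we find that $(\xi,y)=0$. Thus, $\xi'=0$ and $\xi=\hat\eta$.

Define $\psi(v)=\varphi(e^{\eta_{(1)}}v)$, for $v\in\V^0$. The commutator formula gives
\[
e^{\eta_{(1)}}Y(a,z)b=e^{z\lambda(\eta)}\,Y(e^{\eta_{(1)}}a,z)\,e^{\eta_{(1)}}b\qquad(a\in\V^\lambda).
\]
For $\lambda=0$, this shows that $\psi$ is multiplicative for the normally ordered product on $\V^0$. For $\lambda\in\Lambda$, we compare it with \eqref{eq:twopoint} for $y=\varepsilon_\lambda$. As $(\xi,y)=\lambda(\eta)$ and $(y,y)=2$, the series $\psi(Y(a,z)b)$ contains no power of $z$ above $z^2$. Therefore, $\psi(a_{(-4)}b)=0$ and \eqref{eq:C4} gives $\psi(\omega)=0$.

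Now, $e^{\eta_{(1)}}\omega=\omega+\eta+\frac12\kappa(\eta,\eta)\one$, while $\varphi(\eta)=\nu(\eta)+(\hat\eta,\hat\eta)$ and $\varphi(\omega_\Gamma)=\frac12(\hat\eta,\hat\eta)$. It follows that $\varphi(\omega_\UU)=-\nu(\eta)-\frac12B(\eta,\eta)=-q(\nu,\xi)$.
\end{proof}

\subsection{Representation theory}

\begin{lemma}\label{lem:C1}
Let $N$ be a weak $\UU$-module generated by a finite-dimensional subspace $N_0$ that is preserved by $L_0$ and the $a_{(n)}$, with $a\in\fa$ and $n\ge0$. Then, $N$ is grading-restricted and $C_1$-cofinite.
\end{lemma}
\begin{proof}
Choose finitely many homogeneous vectors $u^i$ of positive conformal weight, including a basis of $\fa$, whose classes generate $R_\UU$. By Lemma~\ref{lem:symbol}, the $\bar u^i_{(n)}$ generate $O_N$. Let $O^-$ be the subalgebra generated by those with $n<0$ and let $O'$ be the quotient of $O_N$ by the ideal that these same elements generate.

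For $a\in\fa$ and $n\ge0$, we have $\bar a_{(n)}=0$ because $a_{(n)}$ preserves $N_0$. The homomorphism $R_\UU\to O'(\!(z)\!)$ therefore annihilates $\fa$. By Proposition~\ref{prop:finite}, each $\bar u^i(z)$ has nilpotent image. This image is a polynomial in $z^{-1}$, so its coefficients are nilpotent. Hence, $O'$ is finite-dimensional. As $O_N$ is positively graded, it is a finitely generated $O^-$-module.

It follows that $N$ is spanned by monomials in the $u^i_{(n)}$, $n<0$, applied to a finite-dimensional $L_0$-invariant subspace. Each of these modes raises conformal weights by a positive integer, and only finitely many raise them by a given amount. Both claims follow.
\end{proof}

\begin{proposition}\label{prop:length}
Let $N$ be a grading-restricted $\UU$-module whose conformal weights lie in finitely many cosets of $\ZZ$ and whose generalised $\fa$-weights lie in finitely many sets of the form $\{\nu\}\times(\xi_0+\Gamma)$. Then, $N$ has finite length.
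\end{proposition}
\begin{proof}
Let $u_1=\one,u_2,\dots,u_s$ be vectors, of conformal weights $d_i$, whose classes generate $R_\UU$ over $\Sym\fa$. Choose $m$ with $(\omega_\UU+q)^m=0$ in $R_\UU$. By Result~\ref{res:zhu}, there are relations
\begin{equation}\label{eq:zhurel}
([\omega_\UU]+q)^m\,[u_i]=\sum_jf_{ij}\,[u_j],\qquad f_{ij}\in\Sym\fa,\quad\deg f_{ij}\le2m-1+d_i-d_j,
\end{equation}
in $\Zhu(\UU)$.

Let $\Omega$ be a lowest conformal weight space of a non-zero subquotient of $N$. It is a finite-dimensional $\Zhu(\UU)$-module. Choose a common eigenvector $w\in\Omega^*$ of $[\omega_\UU]$ and $\fa$, with eigenvalues $\Delta$ and $\alpha$. The functionals $w\circ[u_j]$ are not all zero, so \eqref{eq:zhurel} shows that $(\Delta+q(\alpha))^m$ is an eigenvalue of the matrix $(f_{ij}(\alpha))$. Conjugating this matrix by the diagonal matrix with entries $(1+|\alpha|)^{d_i}$ makes every entry $O((1+|\alpha|)^{2m-1})$. Consequently,
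\[
|\Delta+q(\alpha)|\le C(1+|\alpha|)^{2-1/m}.
\]

On the other hand, \eqref{eq:positive} and \eqref{eq:q} give $\re q(\alpha)\ge c|\alpha|^2-C$ for all the $\fa$-weights of $N$, with some $c>0$. Hence, $\re\Delta$ is bounded above by a constant $C_N$ that does not depend on the subquotient. The length of $N$ is then at most the total dimension of its generalised $L_0$-eigenspaces with $\re\Delta\le C_N$, which is finite.
\end{proof}

\begin{corollary}\label{cor:U}
The category $\cC$ of finitely generated grading-restricted $\UU$-modules has an HLZ structure and contains every $\A^\nu$. The category $\cA$ of $\A$-modules belonging to $\Ind\cC$ has an HLZ structure and contains $\tM$ for every weight module $M$.
\end{corollary}
\begin{proof}
The $\fa$-weights of $\UU$ lie in $\{0\}\times\Gamma$, so Lemma~\ref{lem:C1} and Proposition~\ref{prop:length} apply to every module in $\cC$. Proposition~\ref{prop:length} also applies to $\A^\nu$, which is therefore finitely generated. Results~\ref{res:hlz} and \ref{res:ind} now give the HLZ structures. Finally, each vector of $\tM$ lies in a subspace $N_0$ as in Lemma~\ref{lem:C1}, so $\tM\in\Ind\cC$.
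\end{proof}

\section{Fusion}\label{sec:fusion}

\subsection{The tensor structure on $\cW$}

We shall use two standard consequences of the Jacobi identity. The submodule generated by a subspace is spanned by single modes acting on that subspace. The image of an intertwining operator is generated by the coefficients of its values on generating subspaces.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $M\in\cW$. By Corollary~\ref{cor:U}, $\tM$ is generated over $\A$ by a $\UU$-submodule $N\in\cC$. Each $\tM^\nu$ is then a finite sum of quotients of the $\UU$-modules $\A^{\nu-\nu'}\fus N^{\nu'}$, so it belongs to $\cC$. Since $M^\nu\otimes\one\subseteq\tM^\nu$, the assertions about $L_0$ follow.

The charges of $M$ lie in finitely many cosets $\nu_i+Q$. The functor $M\mapsto\bigoplus_i\tM^{\nu_i}$ is exact. By \eqref{eq:decomp} and the surjectivity of $\pi$, it annihilates no non-zero subquotient of $M$. The length of $M$ is thus at most that of its image, which is finite.
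\end{proof}

In particular, $\cW$ is an abelian category.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Call a vector of an $\A$-module \emph{vacuum-like} if it is annihilated by the non-negative modes of all fields of $\V_\Gamma$. These vectors correspond to $\V_\Gamma$-homomorphisms from $\V_\Gamma$ \cite{Li94}, and those of $\tM$ form $M\otimes\one$. The functor $M\mapsto\tM$ from $\cW$ to $\cA$ is therefore fully faithful.

By the commutator formula, an intertwining operator of $\A$-modules sends a pair of vacuum-like vectors to a series with vacuum-like coefficients. Its restriction to such vectors is an intertwining operator of $\V$-modules. As $M\otimes\one$ generates $\tM$, restriction gives a bijection between intertwining operators of the types
\begin{equation}\label{eq:types}
\binom{\tM_3}{\tM_1\ \tM_2}\qquad\text{and}\qquad\binom{M_3}{M_1\ M_2},
\end{equation}
whose inverse is tensoring with the vertex operator map of $\V_\Gamma$.

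Given $M_1,M_2\in\cW$, let $X=\tM_1\fus\tM_2\in\cA$ and let $\mathcal{Y}$ be the universal intertwining operator. The coefficients of the series $\mathcal{Y}(m_1\otimes\one,z)(m_2\otimes\one)$ span a $\V$-module $M$ of vacuum-like vectors. The resulting homomorphism $M\otimes\V_\Gamma\to X$ is injective because $\V_\Gamma$ is simple. It is surjective because $M$ generates $X$.

We claim that $M\in\cW$. Charges add under $\mathcal{Y}$, so the zero modes of $\fh$ act semisimply on $M$. The local finiteness condition holds because $X\in\Ind\cC$. Moreover, if $N_i\in\cC$ generates $\tM_i$, then $X$ is generated by the image of the $\UU$-module $N_1\fus N_2\in\cC$. Thus, $X$ is finitely generated and so is $M$.

We have identified $\cW$ with a full subcategory of $\cA$ that contains the unit $\A$ and is closed under fusion. It inherits the braided tensor structure. By \eqref{eq:types}, its tensor product represents intertwining operators of $\V$-modules. Evaluating on vacuum-like vectors, the convergence statements and the formulae for the structure isomorphisms of $\cA$ become the corresponding ones for $\V$.
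\end{proof}

\subsection{Growth of fusion products}

For $N\in\cC$, put $d(N)=\dim N/C_1(N)$. The next inequality goes back to Nahm \cite{Na}, see also \cite{Mi}. We include the short proof.

\begin{lemma}\label{lem:nahm}
For $N_1,N_2\in\cC$, we have $d(N_1\fus N_2)\le d(N_1)\,d(N_2)$.
\end{lemma}
\begin{proof}
The contragredient of $N_1\fus N_2$ embeds in $(N_1\otimes N_2)^*$, a functional $\theta$ being sent to $F(w_1\otimes w_2)=\langle\theta,\mathcal{Y}(w_1,1)w_2\rangle$ \cite{HLZ}. If $\theta$ vanishes on $C_1(N_1\fus N_2)$ and $\wt u>0$, then the Jacobi identity gives
\begin{align*}
F(u_{(-1)}w_1\otimes w_2)&=\sum_{j\ge0}F(w_1\otimes u_{(j)}w_2),\\
F(w_1\otimes u_{(-1)}w_2)&=-\sum_{j\ge0}(-1)^jF(u_{(j)}w_1\otimes w_2).
\end{align*}
The arguments on the right have smaller total conformal weight than those on the left. By induction, $F$ is determined by its values on the tensor product of graded complements of $C_1(N_1)$ and $C_1(N_2)$.
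\end{proof}

\begin{proposition}\label{prop:growth}
If $\V$ is simple, then there are numbers $c(M)$, for $M\in\cW$, such that
\[
\dim\Hom_\V(M_1\fus\cdots\fus M_n,\V)\le c(M_1)\cdots c(M_n).
\]
\end{proposition}
\begin{proof}
Let $c(M)$ be the least value of $d(N)$ over the submodules $N\in\cC$ that generate $\tM$. The proof of Theorem~\ref{thm:main}(2) and Lemma~\ref{lem:nahm} give $c(M_1\fus M_2)\le c(M_1)c(M_2)$. It remains to show that $\dim\Hom_\V(M,\V)\le d(N)$ for every such $N$.

Restriction embeds $\Hom_\V(M,\V)=\Hom_\A(\tM,\A)$ in $\bigoplus_\nu\Hom_\UU(N^\nu,\A^\nu)$. Since $\A$ is simple, it is spanned by its modes acting on any non-zero vector. Each $\A^\nu$ is therefore a simple $\UU$-module, so a non-zero homomorphism $N^\nu\to\A^\nu$ is surjective. Composing with a fixed non-zero functional on $\A^\nu/C_1(\A^\nu)$ thus embeds $\Hom_\UU(N^\nu,\A^\nu)$ in the dual of $N^\nu/C_1(N^\nu)$. Summing over $\nu$ completes the proof.
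\end{proof}

\section{Rigidity}\label{sec:rigid}

\subsection{A criterion for rigidity}

Etingof and Penneys \cite{EP} showed that a failure of rigidity in the semisimple setting produces $n!$ linearly independent braids. Their argument needs the unit to be a direct summand of the product of an object with its dual, which is not to be expected for relaxed modules. We shall work instead with the unit as a composition factor. Associativity and unit isomorphisms are suppressed, $\beta$ denotes the braiding, and $X^n$ is the $n$-th tensor power of $X$.

\begin{theorem}\label{thm:criterion}
Consider a $\CC$-linear abelian braided monoidal category whose objects have finite length and whose unit $\one$ is simple. Suppose that
\begin{enumerate}
\item[(i)] there is an anti-equivalence $D$ with natural isomorphisms $\Hom(W\fus X,\one)\cong\Hom(W,DX)$, and
\item[(ii)] for all objects $W$ and $Y$, there is an $n$ with $\dim\Hom(W^n\fus Y^n,\one)<n!$.
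\end{enumerate}
Then, the category is rigid and $DX$ is the dual of $X$.
\end{theorem}

We first note some consequences of (i). We have $D\one\cong\one$. The functor $-\fus X$ has a right adjoint, because $\Hom(W\fus X,DZ)\cong\Hom(W,D(X\fus Z))$, so $\fus$ preserves epimorphisms in each variable. Let $\ev_X\colon DX\fus X\to\one$ correspond to the identity of $DX$. As $D$ is faithful, a morphism $f\colon Z\to X$ satisfies
\begin{equation}\label{eq:nondeg}
\ev_X\circ(\id\fus f)=0\quad\Longrightarrow\quad f=0.
\end{equation}

Fix $X$ and write $Y=DX$ and $\ev=\ev_X$. Putting $H=D(Y\fus X)$, we have natural isomorphisms
\begin{equation}\label{eq:H}
\Hom(Y\fus Z,Y)\cong\Hom(Y\fus Z\fus X,\one)\cong\Hom(Z\fus Y\fus X,\one)\cong\Hom(Z,H).
\end{equation}
Let $\theta\colon X\fus Y\to H$ correspond to $\ev\fus\id_Y$ and let $k\colon K\to X\fus Y$ be its kernel. Then, $(\ev\fus\id_Y)\circ(\id_Y\fus k)=0$. Every morphism $f\colon Z\fus X\to\one$ has the form $\ev\circ(f'\fus\id_X)$, so
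\begin{equation}\label{eq:vanish}
(f\fus\id_Y)\circ(\id_Z\fus k)=0.
\end{equation}

\begin{lemma}\label{lem:count}
The unit is not a composition factor of $K$.
\end{lemma}
\begin{proof}
Suppose that there is a subobject $P\subseteq K$ with an epimorphism $\epsilon\colon P\to\one$. Let $c\colon P\to X\fus Y$ be the inclusion. The quotient $I=(X\fus Y)/\ker\epsilon$ contains $P/\ker\epsilon\cong\one$. Put $J=DI$ and $W=J\fus X$, and let $e\colon W\fus Y\to\one$ be the projection onto $J\fus I$ followed by $\ev_I$. Then,
\begin{equation}\label{eq:loop}
e\circ(\id_J\fus c)=\epsilon'\fus\epsilon,
\end{equation}
where $\epsilon'\colon J\to\one$ is the restriction of $\ev_I$ along $\one\to I$. This morphism is non-zero by \eqref{eq:nondeg}, so it is an epimorphism.

On the other hand, $e$ gives zero when it pairs the factor $X$ of $P$ with a different copy of $Y$:
\begin{equation}\label{eq:cross}
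(e\fus\id_Y)\circ(\id_W\fus\beta_{Y,Y})\circ(\id_J\fus c\fus\id_Y)=0.
\end{equation}
To see this, put $f=e\circ(\id_J\fus\beta_{X,Y}^{-1})\colon J\fus Y\fus X\to\one$. By the hexagon axiom and naturality, the left-hand side of \eqref{eq:cross} is
\[
(f\fus\id_Y)\circ(\id_{J\fus Y}\fus c)\circ(\id_J\fus\beta_{P,Y}),
\]
which vanishes by \eqref{eq:vanish}.

Let $H_n=\Hom(W^n\fus Y^n,\one)$. For $1\le m\le n$, let $b_m=\beta_{Y^{m-1},Y}\fus\id_{Y^{n-m}}$ be the automorphism of $Y^n$ that brings the $m$-th factor to the front. Define $\Phi_m\colon H_{n-1}\to H_n$ and $t_m\colon W^{n-1}\fus J\fus P\fus Y^{n-1}\to W^n\fus Y^n$ by
\begin{align*}
\Phi_m(g)&=g\circ(\id_{W^{n-1}}\fus e\fus\id_{Y^{n-1}})\circ(\id_{W^n}\fus b_m),\\
t_m&=(\id_{W^n}\fus b_m^{-1})\circ(\id_{W^{n-1}\fus J}\fus c\fus\id_{Y^{n-1}}).
\end{align*}
By \eqref{eq:loop}, $\Phi_m(g)\circ t_m$ is the composite of $g$ with the epimorphism $\id\fus\epsilon'\fus\epsilon\fus\id$. It thus vanishes only if $g=0$.

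We claim that $\Phi_m(g)\circ t_l=0$ whenever $m>l$. As $b_l^{-1}$ acts only on the first $m-1$ factors, naturality gives $b_m\circ b_l^{-1}=(\id_Y\fus b')\circ b_m$, for an automorphism $b'$ of $Y^{n-1}$. Absorbing $b'$ into $g$, we may assume that $l=1$. The hexagon axiom gives $b_m=(\beta_{Y,Y}\fus\id)\circ(\id_Y\fus b'')$, for another automorphism $b''$ of $Y^{n-1}$. Since $b''$ and $c$ act on different factors, the claim follows from \eqref{eq:cross}.

Suppose now that $\sum_m\Phi_m(g_m)=0$. Composing with $t_1,\dots,t_n$ in turn shows that $g_1,\dots,g_n$ all vanish. Hence, $\dim H_n\ge n\dim H_{n-1}$. As $H_0\ne0$, we obtain $\dim H_n\ge n!$ for all $n$, contradicting (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Because $D$ is exact and $D\one\cong\one$, the unit has the same multiplicity in $H$ as in $Y\fus X\cong X\fus Y$. By Lemma~\ref{lem:count}, it is therefore not a composition factor of the cokernel of $\theta$. Let $\iota\colon\one\to H$ correspond to $\id_Y$ under \eqref{eq:H}. Its image must lie in that of $\theta$.

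Let $P$ now be the pullback of $\theta$ and $\iota$, with projections $c\colon P\to X\fus Y$ and $\epsilon\colon P\to\one$. Then, $\epsilon$ is an epimorphism with kernel isomorphic to $K$. Under \eqref{eq:H}, the equality $\theta\circ c=\iota\circ\epsilon$ becomes
\begin{equation}\label{eq:zig}
(\ev\fus\id_Y)\circ(\id_Y\fus c)=\id_Y\fus\epsilon.
\end{equation}
We also have
\begin{equation}\label{eq:zag}
(\id_X\fus\ev)\circ(c\fus\id_X)=\epsilon\fus\id_X.
\end{equation}
Indeed, \eqref{eq:zig} shows that the two sides agree after applying $\ev\circ(\id_Y\fus-)$, so they agree by \eqref{eq:nondeg}.

Finally, consider the morphism
\[
(\id_X\fus\ev\fus\id_Y)\circ(c\fus k)\colon P\fus K\longrightarrow X\fus Y.
\]
It is zero by \eqref{eq:vanish}. By \eqref{eq:zag}, it also equals $k\circ(\epsilon\fus\id_K)$. Since $\epsilon\fus\id_K$ is an epimorphism, we conclude that $K=0$. Thus, $\epsilon$ is an isomorphism. Equations \eqref{eq:zig} and \eqref{eq:zag} now say that $c\circ\epsilon^{-1}$ is a coevaluation for $\ev$. In a braided category, a dual on one side is also a dual on the other.
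\end{proof}

\subsection{Rigidity of $\cW$}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By parts (1) and (2) and Proposition~\ref{prop:growth}, only hypothesis (i) of Theorem~\ref{thm:criterion} remains to be checked.

Part (1) lets us form the contragredient $M'$ of any $M\in\cW$, the graded dual being taken with respect to both charge and conformal weight. It is a weight module of finite length and $M''\cong M$, so $M\mapsto M'$ is an anti-equivalence of $\cW$. The symmetries of intertwining operators \cite{HLZ} give
\[
\Hom(M\fus N,\V')\cong\Hom(M,N').
\]

Let $\one'\in\V'$ be dual to the vacuum. For $v\in\V_1$, we have
\[
\bigl\langle(L_{-1}+\rho_{(-1)})\one',v\bigr\rangle=\bigl\langle\one',(L_1-\rho_{(1)})v\bigr\rangle=0,
\]
by \eqref{eq:selfdual}. The translation operator of $\sigma^\rho(\V')$ therefore annihilates $\one'$. By \cite{Li94}, there is a non-zero homomorphism $\V\to\sigma^\rho(\V')$. It is an isomorphism because both modules are simple.

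Replacing an intertwining operator $\mathcal{Y}(m,z)$ by $\mathcal{Y}(\Delta(\rho,z)m,z)$ applies $\sigma^\rho$ to its second argument and to its target \cite{Li97}. We thus obtain natural isomorphisms
\[
\Hom(M\fus N,\V)\cong\Hom\bigl(M\fus\sigma^{-\rho}(N),\V'\bigr)\cong\Hom\bigl(M,\sigma^{-\rho}(N)'\bigr).
\]
Hypothesis (i) holds with $DN=\sigma^{-\rho}(N)'$, so $\cW$ is rigid.

When $\rho=0$, duals are contragredients. The twist $e^{2\pi iL_0}$ on $N'$ is then the transpose of that on $N$, so $\cW$ is ribbon.
\end{proof}

\begin{corollary}
For each algebra of Corollary~\ref{cor:main}, fusion is exact on $\cW$ and defines a commutative ring structure on its Grothendieck group.
\end{corollary}

\begin{remark}
This establishes the existence of the Grothendieck fusion rings whose structure constants are predicted in \cite{KRW,FRR,FR}. Whether the standard Verlinde formula computes these constants is a separate question, which is not addressed here.
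\end{remark}

\end{document}
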